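\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[parfill]{parskip}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

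\title{Prime hypotenuses in thin orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $a^2+b^2$ is prime for a Zariski dense set of points $(a,b)$ in any primitive orbit of a subgroup of $\SL_2(\Z)$, provided that the critical exponent is close enough to $1$ and there is no local obstruction. For finitely generated groups we obtain the expected asymptotic formula. Thus the hypotenuse has saturation number one on these thin orbits of Pythagorean triples. The main new step is a level of distribution greater than $1/2$, which we deduce from a bound for the Gowers $U^3$ norm of the orbit. As an application, there are infinitely many primes $a^2+b^2$ for which the partial quotients of $a/b$ are absolutely bounded.
\end{abstract}

\maketitle

\section{Introduction}

Bourgain, Gamburd and Sarnak \cite{BGS} developed the affine sieve to study the prime factors of a polynomial along an orbit of a group of integer matrices. The most difficult groups are the thin ones, which have infinite index in the integer points of their Zariski closure. A standard test case is the hypotenuse on a thin orbit of Pythagorean triples. It has been treated by Kontorovich \cite{Kon}, Kontorovich--Oh \cite{KO}, Hong--Kontorovich \cite{HK}, Bourgain--Kontorovich \cite{BK2} and Ehrman \cite{Ehr}, all of whom find hypotenuses with a bounded number of prime factors. In this paper we find primes.

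We recall the setting. Let $\Delta\le\SL_2(\Z)$ have critical exponent $\delta\le1$, and let $\cO=\Delta v_0$ be the orbit of a primitive vector. A point $v=(a,b)\in\cO$ gives the triple $(a^2-b^2,2ab,a^2+b^2)$, whose hypotenuse we denote by $\N v$. We call $\cO$ \emph{unobstructed} if for each $q\ge1$ there is $v\in\cO$ with $(\N v,q)=1$. The general conjectures of \cite{BGS} predict the following; see also \cite{KO}.

\begin{conjecture}\label{conj}
If $\Delta$ is non-elementary and $\cO$ is unobstructed, then the points $v\in\cO$ with $\N v$ prime are Zariski dense in the plane.
\end{conjecture}

For $\delta$ close to $1$, Bourgain--Kontorovich \cite{BK1} showed that a \emph{linear} form takes prime values on such orbits. Their proof uses the circle method and depends on each value being taken many times. This is not the case for $\N v$, which is at most $x$ for only about $x^\delta$ points of $\cO$. For the hypotenuse they obtained the following.

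\begin{theorem}[Bourgain--Kontorovich \cite{BK2}]
If $\Delta$ is finitely generated, there is no local obstruction and $\delta>1-10^{-17}$, then $\N v$ has at most four prime factors for a Zariski dense set of $v\in\cO$.
\end{theorem}

Behind this lies a level of distribution $x^{7/24-\eps}$, valid as $\delta\to1$. We raise the level past $x^{1/2}$ and prove bilinear estimates which overcome the parity problem. Our main result is as follows. Here $\chi_4$ is the non-trivial character modulo $4$.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. For every finitely generated $\Delta\le\SL_2(\Z)$ there is an even integer $q_0$ such that, for every primitive orbit $\cO$, the following hold as $X\to\infty$, uniformly in convex sets $\cK\subset[-X,X]^2$.
\begin{itemize}
\item[(a)] {\it (Prime values)} We have
\[
\sum_{v\in\cO\cap\cK}\Lambda(\N v)=(\mathfrak S+o(1))\,\#\{v\in\cO\cap\cK:(\N v,q_0)=1\}+O(X^{2-c_0}),
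\]
where
\[
\mathfrak S=\frac{q_0}{\varphi(q_0)}\prod_{p\nmid q_0}\frac{1-\chi_4(p)/p}{1-p^{-2}}>0 .
\]
\item[(b)] {\it (Level of distribution)} Let $g$ be multiplicative, with $g(p^k)=\frac{1+\chi_4(p)}{p^{k-1}(p+1)}$. Then
\[
\sum_{\substack{q\le X^{1+c_0}\\(q,q_0)=1}}\Big|\#\{v\in\cO\cap\cK:q\mid\N v\}-g(q)\,\#(\cO\cap\cK)\Big|\ll X^{2-c_0}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The theorem has content when $2\delta>2-c_0$, so it is essential that $c_0$ does not depend on $\Delta$. We have not computed $c_0$. The method says nothing about Conjecture \ref{conj} for small $\delta$.
\end{remark}

\begin{remark}
In a sparse sequence, a level just below $1/2$ cannot separate primes from products of two primes of nearly equal size; see Ford--Maynard \cite{FM}. To pass this point, we cut the orbit into copies of a shorter orbit. A divisibility condition then restricts the shorter orbit to a lattice. The lattices that occur form a sparse family, and at level $1/2$ a second moment over all lattices just fails to control it. A fourth moment succeeds, and that moment is governed by the $U^3$ norm. Gowers norms enter the work of Green--Sawhney \cite{GS} on Gaussian primes in a different way, through the bilinear sums.
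\end{remark}

\begin{corollary}\label{cor}
There are absolute constants $\delta_0<1$ and $A$ such that the following hold.
\begin{itemize}
\item[(a)] Conjecture \ref{conj} is true for every $\Delta\le\SL_2(\Z)$ with $\delta>\delta_0$.
\item[(b)] There are infinitely many primes $a^2+b^2$, with $a,b>0$, such that all partial quotients of $a/b$ are at most $A$.
\end{itemize}
\end{corollary}

In Section 2 we decompose the orbit by Euclid's algorithm. We prove a spectral gap for congruence twists which is uniform in $\Delta$, and we construct smooth models of the orbit.

In Section 3 we estimate correlations over integer matrices of given determinant.

In Section 4 we show that the orbit and its models are close in the $U^3$ norm.

In Section 5 we compare different models by means of Hecke characters.

In Section 6 we prove the Type I and Type II estimates.

In Section 7 we deduce Theorem \ref{main} and Corollary \ref{cor}.

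\section{The geometry of a thin orbit}

\subsection{Notation}
We write $\Gamma=\SL_2(\Z)$, and $\Gamma(q)$ for its principal congruence subgroups. We identify column vectors in $\Z^2$ with Gaussian integers, so that $\N$ is the norm, and we let $[m]$ be the matrix of multiplication by $m$. For a vector or matrix, $|\cdot|$ is the largest absolute value of an entry, and the \emph{content} is the greatest common divisor of the entries. The matrices in $\Gamma$ with non-negative entries form a monoid $\cM$, which is free on
\[
\mathsf r=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \mathsf l=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]

We fix a finitely generated $\Delta$ and a primitive orbit $\cO=\Delta v_0$. The letters $c$ and $C$ denote small and large positive absolute constants, which may change between occurrences. Exponents $O(1)$ are also absolute. Except in the proof of Lemma \ref{decay}, the parameters $Y,Z,L,V,K,R,1/\rho$ lie between $X^a$ and $X^2$ for some fixed $a>0$. Implied constants may depend on $\Delta$, $\cO$, $a$ and $\eps$.

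\subsection{Standard results}
Besides the large sieve and the divisor bound, we use the following.

\begin{itemize}
\item[(F1)] Let $\mu$ be the uniform measure on $\{1,\mathsf r^{\pm1},\mathsf l^{\pm1},[i]^{\pm1}\}$. Convolution by $\mu$ has norm at most $1-c$ on the functions of mean zero on $\Gamma/\Gamma(q)$, for every $q$. This is a consequence of Selberg's theorem \cite{Sel}.
\item[(F2)] If $G\ge q^C$, each coset of $\Gamma(q)$ in $\Gamma$ contains $O(G^2/[\Gamma:\Gamma(q)])$ matrices with $|g|\le G$ \cite[Theorem 3.2]{NS}.
\item[(F3)] Let $\Phi$ be a smooth function on $\SL_2(\R)$, supported in $|g|\le P$, whose derivatives of order $j$ are $O_j(P^j)$. With Haar measure normalised so that $\Gamma$ has covolume one, Hecke points satisfy \cite{COU}
\[
\frac1{\sigma_1(n)}\sum_{B\in M_2(\Z),\ \det B=n}\Phi(B/\sqrt n)=\int\Phi+O(P^Cn^{-1/5}).
\]
\item[(F4)] If a unitary representation of $\Gamma$ has no almost invariant vectors, then neither has its induction $\pi$ to $\SL_2(\R)$ \cite[III.1]{Mar}. Consequently, for some $c_\pi>0$ and a Sobolev norm $S$, we have $\langle\pi(g)f,f'\rangle\ll|g|^{-c_\pi}S(f)S(f')$ \cite[Chapter V]{HT}.
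\item[(F5)] There is an absolute constant $0<\eta_0\le1/10$ such that, for fixed $q$ and $b$ with $(\N b,q)=1$, and uniformly in squares $\mathcal S\subset[-2X,2X]^2$ of side $X^{1-\eta_0}$,
\[
\sum_{v\in\mathcal S,\ v\equiv b\,(q)}\Lambda(\N v)\sim\frac{4\,\mathrm{area}(\mathcal S)}{\pi\,\#(\Z[i]/q)^\times}.
\]
This is the prime ideal theorem in small regions \cite{Duke}, \cite{Col}.
\end{itemize}

\subsection{Euclid's algorithm}
We define
\[
\cT(Y,R)=\{x\in[Y/R,Y]^2:\ x_1+x_2>Y\}.
\]
An integer vector is \emph{$(Y,R)$-regular} if it equals $\gamma x$ with $\gamma\in\cM$ and $x\in\cT(Y,R)$. In that case $|\gamma|Y/R\le|\gamma x|\le2|\gamma|Y$.

\begin{lemma}\label{euclid}
Let $2\le R\le Y\le X/R$. All but $O(X^2/R)$ integer points of $[1,X]^2$ are regular. The sets $\gamma\cT(Y,R)$, $\gamma\in\cM$, are disjoint. If $\cT(Y,R)$ is replaced by its $Y/10R$-neighbourhood, no point lies in more than two of them.
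\end{lemma}

\begin{proof}
The positive vectors $\gamma^{-1}v$, $\gamma\in\cM$, are the successive stages of the subtractive Euclidean algorithm applied to $v$. The sum of the coordinates at one stage is the larger coordinate at the previous stage, and the smaller coordinate never increases. This gives the last two claims.

Apart from $O(X^2/R)$ exceptions, $|v|>Y$ and $v$ has content at most $Y$. Then there is a first stage $x=\gamma^{-1}v$ with $|x|\le Y$, and it satisfies $x_1+x_2>Y$. Suppose that, say, $x_2<Y/R$. The first column $z$ of $\gamma$ is primitive, $|z|\le2X/Y$, and $\det(z,v)=x_2$. Given $z$ and $x_2$, there are $O(X/|z|)$ choices of $v$. Summing gives $O(X^2/R)$.
\end{proof}

Let $\mathbb T$ be the trivalent tree dual to the Farey tessellation. Its directed edges correspond to $\Gamma/\pm1$. The edges following $\gamma$ are $\gamma\mathsf r$ and $\gamma\mathsf l$, and its reverse is $\gamma[i]$. Let $e$ be the edge dual to the geodesic $(0,\infty)$, and let $e'$ be dual to a Farey geodesic ending at the slope of $v_0$. Let $\mathbb T_0$ be the subtree spanned by $\Delta e\cup\Delta e'$. Since $\Delta$ is finitely generated, only finitely many cosets in $\Delta\backslash\Gamma$ correspond to edges of $\mathbb T_0$. We call this finite set $\Sigma$.

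\begin{lemma}\label{states}
If $\gamma\in\cM$ and $\gamma x\in\cO$ for some positive vector $x$, then $\Delta\gamma\in\Sigma$.
\end{lemma}

\begin{proof}
Write $\gamma x=hv_0$ with $h\in\Delta$. The slope of $hv_0$ lies inside the interval $\gamma(0,\infty)\subset(0,\infty)$. Hence $\gamma e$ lies on the path from $e$ to $he'$.
\end{proof}

\subsection{The spectral gap for congruence twists}
The \emph{level} of a congruence representation of $\Gamma$ is the least $q$ such that it is trivial on $\Gamma(q)$. An irreducible representation of level $q$ has dimension $\gg q^{1/2}$. The next proof is the multiplicity argument of Sarnak--Xue \cite{SX} and Gamburd \cite{Gam}.

\begin{lemma}\label{gap}
There is $q_1=q_1(\Delta)\ge2$ such that, for every irreducible $\varrho$ of level $q>q_1$, the spectrum of $\mu$ on $\ell^2(\Delta\backslash\Gamma)\otimes\varrho$ lies below $1-c$.
\end{lemma}

\begin{proof}
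Suppose that $f$ is a unit vector in the spectral subspace for $[1-c,1]$. Each generator moves the function $F(x)=\|f(x)\|$ by $O(\sqrt c)$ in $\ell^2(\Delta\backslash\Gamma)$. Let $\Sigma^+$ be the set of cosets whose edge lies outside $\mathbb T_0$ and points away from it. Right multiplication by $\mathsf r$ and by $\mathsf l$ maps $\Sigma^+$ injectively into itself, with disjoint images. Therefore $\sqrt2\|F\|_{\Sigma^+}\le\|F\|_{\Sigma^+}+O(\sqrt c)$, with an absolute implied constant. The complement of $\Sigma$ is $\Sigma^+\cup\Sigma^+[i]$, so for small $c$ at least half of the mass of $F^2$ lies on $\Sigma$.

It follows that the compression of $\mu^{*2n}$ to $\ell^2(\Sigma)\otimes\varrho$ has trace at least $(1-c)^{2n}/2$. The corresponding trace is non-negative for every other representation. Summing over the regular representation of $\Gamma/\Gamma(q)$ gives
\[
\tfrac12(1-c)^{2n}\dim\varrho\le\#\Sigma\cdot[\Gamma:\Gamma(q)]\,\mu^{*2n}(\Gamma(q)).
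\]
By (F1), the right side is at most $2\#\Sigma$ for $n=\lceil C\log q\rceil$. If $c$ is small in terms of $C$, this bounds $q$.
\end{proof}

We take $q_0=q_1!$. The same value serves for all conjugates of $\Delta$ in $\Gamma$.

\begin{definition}
A \emph{block of size $X$} is a set
\[
\cA=\{x\in\Z_{>0}^2\cap\cK:\ \gamma_0x\in\cO,\ x\equiv b\ (q_0)\},
\]
where $\gamma_0\in\cM$, the class $b$ is primitive modulo $q_0$, and $\cK\subset\{X/2\le|x|\le X\}$ is convex. We attach to it the function
\[
\kappa(x)=q_0^2\prod_{p\nmid q_0}(1-p^{-2})^{-1}\cdot\mathbf 1_{x\text{ primitive}}\ \mathbf 1_{x\equiv b\,(q_0)},
\]
which has mean value one.
\end{definition}

By Lemma \ref{states}, we may take $\gamma_0$ from a finite list. For $q_0\mid q$, let $\nu(a)$ be the mean value of $\kappa\mathbf 1_{x\equiv a\,(q)}$. This is the uniform probability measure on the primitive classes $a$ modulo $q$ above $b$. The following count uses the smoothing argument of \cite{BKS}.

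\begin{proposition}\label{equi}
If $\cA$ is a block of size $X$ and $q_0\mid q$, then
\[
\#\{x\in\cA:x\equiv a\ (q)\}=\nu(a)\,\#\cA+O(q^CX^{2-c}).
\]
\end{proposition}

\begin{proof}
It suffices to compare two primitive classes $a,a'$ above $b$. Every positive primitive vector is $\gamma v_*$ for a unique $\gamma\in\cM$, where $v_*=(1,1)$. By Lemma \ref{states}, the difference of the two counts is a sum of $O(1)$ expressions
\[
\sum_{\gamma\in\gamma_0^{-1}\Delta\gamma_1\cap\mathcal R}\Psi(\gamma),\qquad \Psi(\gamma)=\mathbf 1_{\gamma v_*\equiv a}-\mathbf 1_{\gamma v_*\equiv a'} .
\]
Here $\mathcal R$ is the set of non-negative $g\in\SL_2(\R)$ with $gv_*\in\cK$. The function $\Psi$ has mean zero on each coset of $\Gamma(q_0)$. It is therefore a combination, with coefficients of total size $q^{O(1)}$, of matrix coefficients of irreducible representations $\varrho$ of level greater than $q_1$.

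Convolve $\mathbf 1_{\mathcal R}$ on both sides with a smooth probability density supported within $\lambda=X^{-c}$ of the identity. This affects only those $\gamma$ which have an entry $O(\lambda X)$, or for which $\gamma v_*$ is within $O(\lambda X)$ of $\partial\cK$. There are $O(\lambda X^{2+\eps})$ of them. The smoothed sum is a combination of integrals over $\mathcal R$ of matrix coefficients of $\mathrm{Ind}_\Delta^{\SL_2(\R)}\varrho$, with Sobolev norms $\lambda^{-O(1)}$.

By Lemma \ref{gap}, we may apply (F4) to the direct sum of all $\ell^2(\Delta\backslash\Gamma)\otimes\varrho$, over all finitely generated $\Delta$ and all $\varrho$ of level greater than $q_1(\Delta)$. This gives an absolute rate of decay $c'$. The smoothed sum is thus $O(q^C\lambda^{-C}X^{2-c'})$, and we take $c$ small.
\end{proof}

\subsection{Construction of smooth models}
A block is essentially a union of copies of a few smaller blocks.

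\begin{lemma}\label{group}
Let $\cA$ be a block of size $X$ and $2\le R\le Y\le X/R$. Apart from $O(X^2/R)$ points, $\cA$ is a disjoint union of $O(R^4)$ sets $\cG'\cA'$. Here $\cA'\subset\cT(Y,R)$ is a block of size $Y$, and $\cG'\subset\cM$ consists of matrices with $|\gamma|\le RX/Y$.
\end{lemma}

\begin{proof}
Discard the irregular points, and cut $\cT(Y,R)$ into cells by a grid of mesh $Y/R^2$. The image of a cell under a relevant $\gamma$ has diameter $O(X/R)$. We may therefore discard the images which meet $\partial\cK$. Sort the remaining pairs by the cell, the coset $\Delta\gamma_0\gamma\in\Sigma$, and $\gamma$ modulo $q_0$.
\end{proof}

Fix a smooth $\phi\ge0$ with integral one, supported in $[-1,1]^2$, and let $\phi_H(x)=H^{-2}\phi(x/H)$. Given a small $\rho$, put $R=\rho^{-\sigma}$, where $\sigma\le1/10$ is a sufficiently small absolute constant. For a block $\cA$ of size $X$ and $\rho^{-C}\le Y\le\rho X$, we define
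\begin{equation}\label{model}
w_{Y,\rho}(v)=\sum_{\substack{\gamma\in\cM,\ x\in\cT(Y,R)\\ \gamma x\in\cA}}\phi_{\rho Y}(\gamma^{-1}v-x),\qquad U_{Y,\rho}=\mathbf 1_{\cA}-\kappa\,w_{Y,\rho}.
\end{equation}
We call each summand a \emph{bump}. It has integral one, and on its support each coordinate is $1+O(\rho R)$ times that of $\gamma x$. Lemma \ref{euclid} shows that $w_{Y,\rho}\ll1$. Bumps are compatible with Lemma \ref{group} at any scale $Y'\ge Y$: the bump of $\gamma'x'$ is the image under $\gamma'$ of the bump of $x'$.

By M\"obius inversion, for $x'\in\cT(Y,R)$ and $q_0\mid q$,
\begin{equation}\label{bump}
\sum_{x\equiv a\,(q)}\kappa(x)\phi_{\rho Y}(x-x')=\nu(a)+O(q^CY^{-1/2}).
\end{equation}
We will also \emph{truncate $\kappa$ at $E$}. This means detecting primitivity by $\sum\mu(d)$ over $d\mid x$ with $(d,q_0)=1$, and keeping only $d\le E$. On $0<|x|\ll X$ the error is $O(X^\eps)$ pointwise and $O(X^2/E)$ in $\ell^1$.

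\begin{definition}
A \emph{window sum of scale $(Y,Z)$} is a function
\[
u(v)=\sum_{\gamma\in\cG}D(\gamma^{-1}v),
\]
where $\cG\subset\{\gamma\in\cM:|\gamma|\le Z\}$, the real function $D$ is supported in $0<|x|\le2Y$, and $D,u\ll1$. We call $D$ the \emph{profile}.

The profile is \emph{$\rho$-rough} if it is supported on primitive vectors and
\[
\sum_{x\in\cK,\ x\equiv a\,(q)}D(x)\ll\rho Y^2\qquad\text{for all convex $\cK$, all $a$ and all }q\le1/\rho.
\]
It is \emph{$\rho$-smooth} if $D(x)=f(x/Y)$, where $\partial^\alpha f\ll_\alpha\rho^{-4|\alpha|}$ and $\hat f(\xi)\ll\rho^{1/2}|\xi|$.
\end{definition}

\begin{lemma}\label{pieces}
Up to a bounded function of $\ell^1$ norm $O(X^2/R)$, each of the following is a sum of $O(R^4)$ window sums of scale $(Y,RX/Y)$:
\begin{itemize}
\item[(a)] the function $U_{Y,\rho}$, with $\rho$-rough profiles;
\item[(b)] the function $w_{Y',\rho}-w_{Y,\rho}$, where $\rho Y\le Y'\le Y$, with $\rho$-smooth profiles.
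\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{group}. In (a) the profile is $\mathbf 1_{\cA'}-\kappa'\cdot(\mathbf 1_{\cA'}*\phi_{\rho Y})$, where $\kappa'$ is attached to $\cA'$. Only $O(\rho Y^2)$ bumps meet $\partial\cK$. Hence the profile is rough by \eqref{bump} and Proposition \ref{equi}, applied to the block $\cA'\cap\cK$.

In (b) we also discard the points which are not $(Y',R)$-regular. The profile is then a sum, over points $x'=\gamma x\in\cA'$ with $x\in\cT(Y',R)$, of the functions
\[
\phi_{\rho Y'}(\gamma^{-1}z-x)-\phi_{\rho Y}(z-x').
\]
The bounds on derivatives follow from $|\gamma|\le R/\rho$. Both bumps have integral one and lie within $2\rho RY$ of $x'$, so $\hat f(\xi)\ll\rho R|\xi|$. In both cases $D$ and $u$ are bounded by Lemma \ref{euclid}.
\end{proof}

\section{Correlations over matrices of given determinant}

\subsection{The determinant equation}

\begin{lemma}\label{det}
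Let $F,G$ be bounded by $1$ and supported on primitive vectors in $[-Y,Y]^2$. Let $1\le W\le Y$, and suppose that
\[
\Big|\sum_{x\in\cK,\ x\equiv a\,(q)}F(x)\Big|\le Y^2/W
\]
for all convex $\cK$, all $a$ and all $q\le W$. Then
\[
\sum_n\Big|\sum_{\det(x,y)=n}F(x)G(y)\Big|\ll Y^{4+\eps}W^{-c}.
\]
\end{lemma}

\begin{proof}
The term $n=0$ is $O(Y^2)$. We must therefore bound $T(\lambda)=\sum\lambda(\det(x,y))F(x)G(y)$, where $|\lambda|\le1$ and $\lambda(0)=0$. Put $Q=W^{1/10}$ and $P=Q^{1/20}$. Split $0<|n|\le2Y^2$ into $O(P^2)$ intervals $I$ of length about $Y^2/P^2$. On each $I$, let $\lambda_1$ be the orthogonal projection of $\lambda$ onto the span of the functions $e(an/q)$ with $q\le Q$. These $O(Q^2)$ functions are almost orthogonal on $I$, so the coefficients are $O(1)$. Summing over $x$ first gives $T(\lambda_1)\ll P^2Q^4Y^4/W$.

The remainder $\lambda_2=\lambda-\lambda_1$ satisfies $\sum|\lambda_2|^2\ll Y^2$. On each $I$ it is orthogonal to all functions of period at most $Q$. By Cauchy--Schwarz,
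\begin{equation}\label{cs}
|T(\lambda_2)|^2\ll Y^2\sum_{x,x'\text{ primitive}}\Big|\sum_{|y|\le Y}\lambda_2(n)\overline{\lambda_2(n')}\Big|,\qquad n=\det(x,y),\quad n'=\det(x',y).
\end{equation}
If $y$ has content $t$, then $\det(x,y)=n$ has $O(tY/|y|)$ solutions, and none unless $t\mid n$. Hence each pair of non-zero integers $(n,n')$ arises from $O(Y^{2+\eps})$ triples $(x,x',y)$. By Cauchy--Schwarz, any set of $O(Y^{6+\eps}/P)$ triples contributes $O(Y^{6+\eps}P^{-1/2})$ to the sum in \eqref{cs}.

We may thus assume that $m=|\det(x,x')|\ge Y^2/P$. We have $x'\equiv\xi x\ (m)$ for a unit $\xi$, and $y\mapsto(n,n')$ maps $\Z^2$ bijectively onto the lattice $n'\equiv\xi n\ (m)$. The preimage of a box $I\times I'$ has diameter $O(Y/P)$, so we may discard the boxes whose preimage meets the boundary of $|y|\le Y$. Two pairs $(x,x')$ with the same $(m,\xi)$ differ by an integer matrix with entries $O(P)$. It therefore suffices to prove, for each $I$ and $I'$, that
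\begin{equation}\label{Asum}
\sum_{m\le2Y^2}\ \sideset{}{^*}\sum_{\xi\bmod m}|A(m,\xi)|^2\ll Y^{8+\eps}/Q,\qquad A(m,\xi)=\sum_{\substack{n\in I,\ n'\in I'\\ n'\equiv\xi n\,(m)}}\lambda_2(n)\overline{\lambda_2(n')}.
\end{equation}
Indeed, this gives $|T(\lambda_2)|^2\ll Y^{8+\eps}(P^{-1/2}+P^8Q^{-1/2})$.

Sort the terms of $A$ by $d=(n,m)=(n',m)$, and detect the congruence by characters modulo $m/d$. Apply Parseval in $\xi$, and pass to primitive characters by M\"obius inversion. With $E_h(\chi)=\sum_{hn\in I}\lambda_2(hn)\chi(n)$, we obtain
\[
\sideset{}{^*}\sum_{\xi}|A(m,\xi)|^2\ll\frac{Y^\eps}m\sum_{hf\mid m}h^2\sideset{}{^*}\sum_{\chi\bmod f}|E_h(\chi)|^4,
\]
plus the same expression for $I'$. By construction, $E_h(\chi)=0$ when $hf\le Q$. Put $s_h=\sum_{h\mid n}|\lambda_2(n)|^2$. The multiplicative large sieve, applied to $E_h^2$, gives
\[
\sum_{f\le2Y^2/h}\ \sideset{}{^*}\sum_{\chi\bmod f}|E_h(\chi)|^4\ll Y^{4+\eps}h^{-2}s_h^2 .
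\]
The sum over $m$ produces the factor $Y^\eps/hf\le Y^\eps/Q$. Since $\sum_hs_h^2\ll Y^{4+\eps}$, we obtain \eqref{Asum}.
\end{proof}

\subsection{Pair correlation of a profile}
Fix a smooth $\Omega\ge0$ on $M_2(\R)$, equal to $1$ on $|B|\le1$ and supported in $|B|\le2$. Given $Y=LV$ and $2\le K\le V$, put $\cV=\Z^2\cap\cT(V,K)$ and
\begin{equation}\label{eta}
\eta=\frac1{L^4V^4}\sum_{v,v'\in\cV}\ \sum_{L^2/2\le n\le2L^2}\Big|\sum_{\det B=n}\Omega\Big(\frac B{K^3L}\Big)D(Bv)D(Bv')\Big|,
\end{equation}
where $B$ runs over integer matrices.

\begin{lemma}\label{pair}
There are absolute constants $c_1,C_1>0$ such that $\eta\ll K^C\rho^cX^\eps$ in each of the following cases:
\begin{itemize}
\item[(a)] $D$ is $\rho$-rough, $Y\ge1/\rho$ and $V=\rho^{-c_1}$;
\item[(b)] $D$ is $\rho$-smooth and $L,V\ge\rho^{-C_1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Each pair $v,v'$ contributes $O(K^{12}L^4)$ to the sum. Let $k=\det(v,v')$. If $k\ne0$, we use $x=Bv$ and $y=Bv'$ as coordinates, so that $\det(x,y)=k\det B$. Fourier inversion gives
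\begin{equation}\label{sep}
\Omega\Big(\frac B{K^3L}\Big)=\int\hat\Omega(\Xi)\,e\Big(\frac{\xi\cdot x+\xi'\cdot y}Y\Big)d\Xi,\qquad|\xi|,|\xi'|\ll|\Xi|V^2/|k| .
\end{equation}

(a) There are $O(V^3)$ pairs with $k=0$. For the others, integrality of $B$ is a condition on $x$ and $y$ modulo $k$. Fix these classes. By partial summation, Lemma \ref{det} applies with $W^{-1}\ll\rho V^2(1+|\Xi|)$. Hence $\eta\ll K^{12}/V+V^C\rho^cX^\eps$, and we take $c_1$ small.

(b) Put $P=\rho^{-1/100}$. There are $O(V^4/P)$ pairs with $|k|<V^2/P$. For the others we apply (F3), and then replace the sum over $n$ by an integral. The errors contribute $O((K/\rho)^CL^{-1/3})$ to $\eta$. The main term for the pair $v,v'$ is $O(L^{4+\eps})$ times the total variation of the image under $\det$ of the measure
\[
\Omega(B/K^3)f(Bv/V)f(Bv'/V)\,dB\qquad\text{on }M_2(\R).
\]
By \eqref{sep}, this variation is $\ll P^2\int|\hat\Omega(\Xi)|\,\|h_\Xi\|_1\,d\Xi$. Here $h_\Xi$ is the image of $f(x)f(y)e(\xi\cdot x+\xi'\cdot y)\,dx\,dy$ under $\det(x,y)$. With $y^\perp=(y_2,-y_1)$, we have
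\[
|\hat h_\Xi(t)|\le\int|f(y)|\,|\hat f(ty^\perp-\xi)|\,dy\ll\min\big(|t|^{-1},\ \rho^{1/2}(|t|+|\xi|)\big),
\]
where the first bound follows from Cauchy--Schwarz. Since $h_\Xi$ has bounded support, Plancherel gives $\|h_\Xi\|_1\ll(1+|\xi|)\rho^{1/8}$. The main terms therefore contribute $O(P^3\rho^{1/8}X^\eps)$.
\end{proof}

The next lemma explains how the matrices $B$ arise. Let $\cH$ be the set of $g\in\bigcup_j[i]^j\cM$ with $Z/K\le|g|\ll KZ$. Then $\#\cH\ll K^2Z^2$.

\begin{lemma}\label{transfer}
Let $u$ be a window sum of scale $(Y,Z)$, with $Y=LV$ and $K\le\min(V,Z)$. All but $O(Z^2V^2/K)$ integer vectors of size $O(ZV)$ can be written, uniquely, as $gv$ with $g\in\cH$ and $v\in\cV$. If $M$ is an integer matrix with $|M|\ll L$ and $\det M\asymp L^2$, and $g\in\cH$, then
\[
u(Mgv)=\sum_Bc_BD(Bv)\qquad(v\in\cV).
\]
Here $B$ runs over the $K^{O(1)}$ matrices in $\Gamma Mg$ with $|B|\le K^3L$, and $c_B\in\{0,1\}$ does not depend on $v$.
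\end{lemma}

\begin{proof}
The first claim is Lemma \ref{euclid}. For the second, let $B=\gamma^{-1}Mg$ with $\gamma\in\cG$, and suppose $D(Bv)\ne0$. Each entry of $B$ is $\pm\det(p,p')$, where $p$ is a row of $\gamma^{-1}M$ and $p'$ is a row of $g^{-1}$. Now
\[
|\det(p,p')|\,|gv|\ll|p|\,|p'\cdot gv|+|p'|\,|p\cdot gv|\ll ZLV+|g|Y,
\]
while $|gv|\ge|g|V/K$. Hence $|B|\ll K^2L$. Finally, two matrices of size at most $K^3L$ in $\Gamma Mg$ differ by an element of $\Gamma$ of size $O(K^6)$.
\end{proof}

\section{Gowers uniformity of the orbit}

For a real function $u$ supported in $|x|\ll X$, we define
\[
\|u\|_{U^3(X)}^8=X^{-8}\sum_{x,y_1,y_2,y_3\in\Z^2}\ \prod_{\omega\in\{0,1\}^3}u\Big(x+\sum_j\omega_jy_j\Big).
\]
This is a norm, and its usual extension to complex functions is invariant under multiplication by linear phases. If $u$ is bounded, then $\|u\|_{U^3(X)}^8\ll X^{-2}\|u\|_1$.

We first write a typical vector as a small matrix times a primitive vector. This plays the role of the amplifier in the work of Duke--Friedlander--Iwaniec \cite{DFI} on Kloosterman fractions. Let $M$ be uniformly distributed over the integer matrices with $|M-L\cdot\mathrm{Id}|\le L/10$.

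\begin{lemma}\label{amp}
If $X\ge L^5$ and $G$ is bounded and supported in $0<|v|\ll X$, then
\[
\sum_vG(v)=\zeta(2)\,\E_M\det M\sum_{z\text{ primitive}}G(Mz)+O(X^2L^{-1/6}).
\]
\end{lemma}

\begin{proof}
Put
\[
r(v)=\E_M\det M\cdot\mathbf 1_{v\in M\Z^2}=\sum_{\xi\in(\mathbb Q/\Z)^2}p(\xi)e(\xi\cdot v),
\]
where $p(\xi)$ is the probability that $M^T\xi\in\Z^2$. If $\xi$ has order $q$, this event says that both columns of $M$ lie in a lattice of index $q$. Thus $p(\xi)=q^{-2}+O(q/L)$. Moreover $p(\xi)\ll q^{-2}$ always, because a lattice of index $q$ with two independent vectors of size $O(L)$ has $O(L^2/q)$ points of that size. The frequencies that occur are $\gg L^{-4}$ apart.

By the large sieve, on any square of side at least $L^4$ the function $r(v)$ differs by $O(L^{-1/3})$ in mean square from
\[
\sum_{q\le L^{1/3}}q^{-2}\sum_{\mathrm{ord}\,\xi=q}e(\xi\cdot v)=\sum_{d\mid v}\ \sum_{f\le L^{1/3}/d}\frac{\mu(f)}{f^2}.
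\]
Let $\tau(v)$ count the positive integers dividing $v$. We deduce that
\[
\sum_{0<|v|\le X'}|r(v)-\tau(v)/\zeta(2)|\ll X'^2L^{-1/6}\qquad(X'\ge L^4).
\]
The left side is $O(X'^2)$ for every $X'$. Restricting to primitive $z$ replaces $r(v)$ by $\sum_{d\mid v}\mu(d)r(v/d)$. Since $\sum_{d\mid v}\mu(d)\tau(v/d)=1$, the lemma follows on using the first bound for $d\le L$ and the second for $d>L$.
\end{proof}

\begin{proposition}\label{gowers}
Let $u$ be a window sum of scale $(Y,Z)$. Suppose that $Y=LV$, $K^C\le\min(L,V)$ and $Z\ge L^C$. Then
\[
\|u\|_{U^3(YZ)}^{64}\ll X^\eps\big(K^{-1}+K^C\eta^{1/2}\big).
\]
\end{proposition}

\begin{proof}
{\it Step 1: cubes of small matrices.} We have $\|u\|^8=(YZ)^{-2}\sum_xu(x)F(x)$, where
\[
F(x)=(YZ)^{-6}\sum_{y_1,y_2,y_3}\prod_{\omega\ne0}u\Big(x+\sum\omega_jy_j\Big)\ll1 .
\]
Apply Lemma \ref{amp} to $uF$. Then add $\xi_1+\xi_2+\xi_3$ to the first row of $M$, where the $\xi_j$ are uniform in $\Z^2\cap[1,L/K]^2$. This costs $O(1/K)$, and replaces $x=Mz$ by $x+h_1+h_2+h_3$, with $h_j=(\xi_j\cdot z,0)$.

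After the substitution $y_j\mapsto y_j-h_j$, each factor in $F(x+h_1+h_2+h_3)$ is independent of at least one $h_j$. Three applications of Cauchy--Schwarz give
\[
\|u\|^{64}\ll\frac1K+\frac1{Z^2V^2}\sum_{|z|\ll ZV}\mathcal B(z),\qquad\mathcal B(z)=\E\prod_\omega u(M_\omega z).
\]
Here $M_\omega$ is obtained by adding $\sum_j\xi_j^{\omega_j}$ to the first row of $M$, and the average is over $M$ and independent copies $\xi_j^0,\xi_j^1$. We have $0\le\mathcal B(z)\ll1$. By Lemma \ref{transfer}, we may replace the sum over $z$ by a sum over $gv$ with $g\in\cH$ and $v\in\cV$.

{\it Step 2: the determinants are almost coprime.} Put $n_\omega=\det M_\omega\in[L^2/2,2L^2]$ and $Q=\prod_{\omega\ne0}n_\omega$. Let $t$ be the content of $M_0$. Outside an event of probability $O(K^{-3})$, the second row of $M$ has content at most $K^3$, and so $t\le K^3$.

Let $\omega_j=1$. The variable $\xi_j^1$ does not occur in $n_0$, and $n_\omega$ is an affine function of it, whose coefficients are the entries of the second row up to sign. So any divisor $d>K^6$ of $n_0$ divides $n_\omega$ with conditional probability $O(K^{-3})$. Outside an event of probability $O(L^\eps K^{-3})$, we therefore have
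\begin{equation}\label{coprime}
(n_0,t^2Q)\le K^{48}.
\end{equation}
As $\#\cH\ll K^2Z^2$, the exceptional event contributes $O(L^\eps/K)$.

{\it Step 3: moving one vertex.} Fix the matrices $M_\omega$, subject to \eqref{coprime}. By Lemma \ref{transfer},
\[
\Big|\sum_{v\in\cV}\prod_\omega u(M_\omega gv)\Big|\le S(g):=\sum_{\substack{B_\omega\in\Gamma M_\omega g\\|B_\omega|\le K^3L}}\Big|\sum_{v\in\cV}\prod_\omega D(B_\omega v)\Big| .
\]
The coset $\Gamma M_\omega g$ depends only on $g$ modulo $n_\omega$. By (F2), $\sum_{g\in\cH}S(g)$ is $O(K^2Z^2)$ times the mean of $S$ on $\Gamma/\Gamma(n_0Q)$.

In this mean, replace $g$ by $gh$ and average over $h\in\Gamma(Q)$. The cosets with $\omega\ne0$ do not move, while $\Gamma M_0gh$ is uniformly distributed over an orbit. Write $M_0g=\gamma\,\mathrm{diag}(t,n_0/t)\,\gamma'$ with $\gamma,\gamma'\in\Gamma$. The elements $h=\gamma'^{-1}\mathsf r^{Qj}\gamma'$ show that the orbit has size at least $n_0/(n_0,t^2Q)\gg L^2K^{-48}$. Hence the mean of $S$ is
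\[
\ll K^CL^{-2}\max_{|\Psi|\le1}\ \sum_{\substack{\det B=n_0\\|B|\le K^3L}}\Big|\sum_{v\in\cV}D(Bv)\Psi(v)\Big| .
\]
There are $O(K^CL^{2+\eps})$ matrices $B$ in this sum. By Cauchy--Schwarz, the last expression is
\[
\ll K^CL^{-1+\eps}\bigg(\sum_{v,v'}\Big|\sum_{\det B=n_0}\Omega\Big(\frac B{K^3L}\Big)D(Bv)D(Bv')\Big|\bigg)^{1/2}.
\]
Each value of $n_0$ has probability $O(L^{-2+\eps})$. The average of this bound is therefore $O(K^CL^\eps V^2\eta^{1/2})$.
\end{proof}

\begin{corollary}\label{uniform}
For a block of size $X$ and $\rho^{-C}\le Y\le\rho^CX$, we have $\|U_{Y,\rho}\|_{U^3(X)}\ll\rho^cX^\eps$.
\end{corollary}

\begin{proof}
Let $Y_0$ be a large absolute power of $1/\rho$. Choose $Y_0\le\dots\le Y_J=Y$ with $Y_j\le Y_{j-1}/\rho$ and $J\ll1$. Then
\[
U_{Y,\rho}=U_{Y_0,\rho}+\sum_{j=1}^J\kappa\cdot(w_{Y_{j-1},\rho}-w_{Y_j,\rho}).
\]
In the last sum we truncate $\kappa$ at $R$. It becomes a combination of linear phases with coefficients of total size $O(R)$. Now apply Lemma \ref{pieces}, Proposition \ref{gowers} and Lemma \ref{pair}. We take $V=\rho^{-c_1}$ for the rough profiles and $L=\rho^{-C_1}$ for the smooth ones, and we let $K$ be a small absolute power of $1/\rho$. In each case $L=\rho^{-O(1)}$, so the condition $Z\ge L^C$ holds. The result is $O(X^\eps(R^{-1/8}+R^C\rho^c))$, with $c$ and $C$ independent of $\sigma$. This suffices when $\sigma$ is small.
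\end{proof}

\section{Comparison of smooth models}

For complex $z\ne0$, $k\in\Z$ and $t\in\R$, let $\chi_{k,t}(z)=e^{ik\arg z}(\N z)^{it/2}$. For a function $w$ supported in $|z|\asymp X$, we put
\[
\widetilde w(k,t)=X^{-2}\int_{\R^2}w(z)\chi_{k,t}(z)\,dz .
\]
The next lemma is an elementary counterpart, useful only for $\delta$ near $1$, of the Fourier decay theorem of Bourgain--Dyatlov \cite{BD}.

\begin{lemma}\label{decay}
Let $w=w_{Y,\rho}$ with $\rho^{-C}\le Y\le\rho^CX$, and put $\Theta=2+|k|+|t|$.
\begin{itemize}
\item[(a)] We have $\widetilde w(k,t)=X^{-2}\sum_{v\in\cA}\chi_{k,t}(v)+O(1/R+\Theta\rho R)$.
\item[(b)] For every $j$, we have $\widetilde w(k,t)\ll_j\big(1+|k|\rho^2Y^2/X^2+|t|\rho\big)^{-j}$.
\item[(c)] We have $\widetilde w(k,t)\ll\Theta^{-c}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\chi_{k,t}$ varies by $O(\Theta\rho R)$ on each bump. Part (b) follows by integration by parts: the generators of rotation and dilation cost $O(|\gamma|^2/\rho)$ and $O(1/\rho)$ when applied to a bump.

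In (c) we may assume, by (b), that $\Theta$ is large and at most $\min((X/Y)^3,X^2)$. Put $Z=\Theta^{1/3}$, and let $K$ be a small absolute power of $\Theta$. Apply Lemma \ref{group} with $X/Z\ge Y$ and $K$ in place of $Y$ and $R$. The error in $\widetilde w$ is $O(1/K)$.

Let $z_1,z_2\in\Z[i]$ be the columns of $\gamma$. Write $z_2/z_1=\xi+iy$, so that $\xi\ge0$ and $y=1/\N z_1$. Then $\gamma x=z_1x_2(s+\xi+iy)$, where $s=x_1/x_2$. After integrating over $x_2$, we have to bound $O(K^4)$ expressions
\begin{equation}\label{bessel}
Z^{-2}\sum_{\gamma\in\cM,\ |\gamma|\le KZ}\Big|\int_{1/4K}^{4K}F(s)\chi_{k,t}(s+\xi+iy)\,ds\Big|,
\end{equation}
where $F\ll1$ does not depend on $\gamma$.

The matrices with $|z_1|<Z/K^{10}$ contribute $O(K^{-8})$. For the others, $\xi\le K^{O(1)}$ and $y=Z^{-2}K^{O(1)}$. With $\tau=ky$, we then have $|t|+|\tau|\ge K^{-O(1)}\Theta^{1/3}$ and
\[
\chi_{k,t}(s+\xi+iy)=\exp\Big(it\log(s+\xi)+\frac{i\tau}{s+\xi}\Big)+O(K^C\Theta^{-1/3}).
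\]
The points $\xi+iy$ lie in the $\Gamma$-orbit of $i$, with multiplicity at most four. As this orbit is uniformly discrete in the hyperbolic plane, only $O(K^CZ^4\Theta^{-1/18})$ pairs $\gamma,\gamma'$ have $|\xi'-\xi|<\Theta^{-1/18}$.

For any other pair, put $d=\xi'-\xi$. The difference of the two phases has derivative $P(s)(s+\xi)^{-2}(s+\xi')^{-2}$, where $P$ has degree at most three and
\[
P(-\xi)=-\tau d^2,\qquad P'(-\xi)=td^2-2\tau d .
\]
So $P$ has a coefficient of size at least $K^{-O(1)}\Theta^{1/6}$. Hence $|P(s)|\ge\Theta^{1/12}$ on the range of integration, outside a set of measure $O(K^C\Theta^{-1/36})$. By the first derivative test, the inner product of the two exponentials is $O(K^C\Theta^{-1/36})$. Cauchy--Schwarz now bounds the remaining part of \eqref{bessel} by $O(K^C\Theta^{-1/72})$.
\end{proof}

\begin{lemma}\label{mean}
Let $1\le T\le K$ and $P\le X^C$, or let $P$ be at most any fixed power of $X$. If $a_n\ll X^\eps$ is supported on Gaussian integers with $|n|\asymp P$, then
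\[
\sum_{|k|\le K}\int_{-T}^T\Big|\sum_n\frac{a_n\chi_{k,t}(n)}{\N n}\Big|^2dt\ll X^\eps\Big(1+\frac{KT}{P^2}\Big).
\]
\end{lemma}

\begin{proof}
Using Fej\'er kernels, the left side is $O(X^\eps KTP^{-4})$ times the number of pairs $(n,n+h)$ with $|h|\ll P/T$ and $|\det(n,h)|\ll P^2/K$. The case $h=0$ gives $O(P^2)$ pairs. If $h\ne0$ has content $d$, each value of the determinant allows $O(Pd/|h|)$ values of $n$. The total is $O(P^2+(1+P^2/K)P^{2+\eps}/T)$.
\end{proof}

From now on $\cA$ is a block of size $X$. For a small absolute constant $\theta_1>0$, to be fixed in Section 6, we set
\begin{equation}\label{star}
\rho_*=X^{-\theta_1},\qquad Y_*=X^{1-\eta_0/4},\qquad w_*=w_{Y_*,\rho_*},\qquad U=\mathbf 1_{\cA}-\kappa w_* .
\end{equation}
We write $m\sim L$ for $L^2/2\le\N m\le2L^2$. The letters $\alpha_m,\beta_n$ denote arbitrary complex numbers of modulus at most one.

\begin{proposition}\label{mellin}
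Let $j\ge2$ be a fixed integer and $L_0=\min(L,X/L)\ge X^{1/j}$. Suppose that $\rho^{-C}\le Y\le\rho^CX$ and that $J=(1+L_0/Y)/\rho$ satisfies $J^C\le X^{1/j}$. Then
\[
\sum_{m\sim L}\sum_n\alpha_m\beta_n\,\kappa(mn)\,(w_{Y,\rho}-w_*)(mn)\ll X^{2+\eps}\max(\rho,\rho_*)^{c/j}.
\]
\end{proposition}

\begin{proof}
It suffices to prove the bound without $\kappa$. Indeed, we can truncate $\kappa$ at $E$ and split $m$ and $n$ into residue classes, at the cost of a factor $E^C$ and an error $O(X^{2+\eps}/E)$. We then take $E$ to be a small power of the saving.

Put $u=w_{Y,\rho}-w_*$. By Mellin inversion the sum is $\ll X^2\sum_k\int|\widetilde u\,AB|\,dt$. Here $A$ and $B$ are sums as in Lemma \ref{mean}, with $P=L_0$ and $P=X/L_0$ respectively. Plancherel gives $\|\widetilde u\|_2\ll1$. On any range of $(k,t)$, H\"older's inequality therefore gives
\[
\|\widetilde uAB\|_1\ll\|\widetilde u\|_\infty^{1/j}\,\|A^j\|_2^{1/j}\,\|B\|_2 .
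\]
We apply Lemma \ref{mean} to $A^j$ and $B$, in two ranges.

For $\Theta\le X^{1/10}$, both $L^2$ norms are $O(X^\eps)$. Also $\widetilde u\ll\max(\rho,\rho_*)^c$, by Lemma \ref{decay}(a) if $\Theta\le\max(\rho,\rho_*)^{-1/2}$ and by Lemma \ref{decay}(c) otherwise.

For $\Theta>X^{1/10}$, Lemma \ref{decay}(b) shows that $\widetilde w_*$ is negligible, and that we may assume $|k|\le X^{2+\eps}/(\rho Y)^2$ and $|t|\le X^\eps/\rho$. Both $L^2$ norms are then $O(X^\eps J^2)$, while $\widetilde u\ll X^{-c}$ by Lemma \ref{decay}(c).
\end{proof}

\section{Bilinear forms and the level of distribution}

We use three absolute constants $\theta_1>\theta_2>\theta_3>0$. The first is sufficiently small, and each of the others is sufficiently small in terms of its predecessor. In Propositions \ref{II} and \ref{I}, the exponent $c$ in the conclusion depends on all three. The quadratic form enters through the following observation.

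\begin{lemma}\label{divisor}
Let $h\in\Gamma$, with $|h|\le X^C$, not be a power of $[i]$. Then there are $O(X^\eps)$ primitive $m\in\Z[i]$ for which $[m]h[m]^{-1}$ or $[m]^{-1}h[m]$ is integral.
\end{lemma}

\begin{proof}
Every integer matrix acts as $z\mapsto pz+q\bar z$, with $2p,2q\in\Z[i]$. For $h$ we have $q\ne0$. Conjugation by $[m]$ replaces $q$ by $qm/\bar m$. Since $(m,\bar m)$ divides $2$, integrality forces $\bar m\mid4q$. The other case follows on replacing $m$ by $\bar m$.
\end{proof}

\subsection{Type II sums}

\begin{lemma}\label{matrix}
Let $u$ be a window sum of scale $(Y,Z)$ which is supported on primitive vectors. Let $Y=LV$ and $K\le\min(V,Z)$. Then
\[
\sum_{m\sim L}\sum_n\alpha_m\beta_nu(mn)\ll X^\eps(YZ)^2\Big(\frac1K+K^C\Big(\frac LZ+\eta^{1/4}\Big)\Big).
\]
\end{lemma}

\begin{proof}
Only primitive $m$ contribute. By Lemma \ref{transfer}, up to an error $O((YZ)^2/K)$ the sum is
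\[
T=\sum_{g\in\cH}\sum_{v\in\cV}\beta_{gv}\,(\mathbf C\mathbf D)_{g,v}.
\]
The inner index of this matrix product runs over pairs $(m,B)$ with $m\sim L$ primitive, $\det B=\N m$ and $|B|\le K^3L$. We have $\mathbf D_{(m,B),v}=D(Bv)$. The entry $\mathbf C_{g,(m,B)}$ is bounded by $1$, and vanishes unless $B\in\Gamma[m]g$.

The $(g,g')$ entry of $\mathbf C\mathbf C^*$ is at most $K^{O(1)}$ times the number of $m$ with $\Gamma[m]g=\Gamma[m]g'$. By Lemma \ref{divisor}, this number is $O(X^\eps)$, except for four values of $g'$ for each $g$. Hence $\mathbf C\mathbf C^*=\mathbf E_1+\mathbf E_2$, where
\[
\|\mathbf E_1\|_{\mathrm{op}}\ll K^CL^2,\qquad\|\mathbf E_2\|_{\HS}\ll K^CZ^2X^\eps .
\]
By the polar decomposition, $\mathbf C^*\mathbf C$ has a decomposition with the same bounds. Therefore
\[
|T|^2\ll K^2Z^2V^2\operatorname{tr}(\mathbf D^*\mathbf C^*\mathbf C\mathbf D)\ll X^\eps K^CZ^2V^2\big(L^2\|\mathbf D\|_{\HS}^2+Z^2\|\mathbf D^*\mathbf D\|_{\HS}\big).
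\]
Each $B$ occurs with $O(X^\eps)$ values of $m$, so $\|\mathbf D\|_{\HS}^2\ll X^\eps K^CL^4V^2$. For the same reason, as a positive semidefinite matrix, $\mathbf D^*\mathbf D$ is at most $O(X^\eps)$ times the matrix with entries
\[
\sum_{L^2/2\le\det B\le2L^2}\Omega\Big(\frac B{K^3L}\Big)D(Bv)D(Bv').
\]
These entries are $O(K^CL^4)$, and their absolute values sum to at most $L^4V^4\eta$. Hence $\|\mathbf D^*\mathbf D\|_{\HS}\ll X^\eps K^CL^4V^2\eta^{1/2}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{II}
If $X^{\theta_2}\le L\le2X^{1/2-\theta_2}$, then
\[
\sum_{m\sim L}\sum_n\alpha_m\beta_nU(mn)\ll X^{2-c}.
\]
\end{proposition}

\begin{proof}
Put $\rho=X^{-\theta_3}$, $V=\rho^{-c_1}$ and $Y=LV$. Write $U=U_{Y,\rho}+\kappa\cdot(w_{Y,\rho}-w_*)$. Proposition \ref{mellin}, with $j=\lceil1/\theta_2\rceil$, handles the second term.

To the first term we apply Lemmas \ref{pieces}(a), \ref{matrix} and \ref{pair}(a), with $K$ a small absolute power of $1/\rho$. Here $L/Z\ll VX^{-2\theta_2}\le\rho$. We obtain $O(X^{2+\eps}(1/R+R^C\rho^c))$, with $c$ and $C$ independent of $\sigma$. This suffices when $\sigma$ is small.
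\end{proof}

\subsection{Type I sums}
The next lemma is the step which crosses the level $1/2$.

\begin{lemma}\label{fourth}
Let $D\ll1$ be real and supported on primitive vectors with $|x|\le2Y$. Let $Y=LV$ with $K\le V\le L$, and suppose that $\|D\|_{U^3(Y)}\ll V^{-8}$. Then
\[
\sum_{d\sim L}\ \sum_{\gamma\in\Gamma,\ |\gamma|\le Z}\Big|\sum_{x:\ d\mid\gamma x}D(x)\Big|\ll X^\eps(YZ)^2\Big(\frac1{K^2}+\frac{K^C}V\Big(1+\frac LZ\Big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
Only primitive $d$ contribute. The inner sum is the sum $S(\mathcal L)$ of $D$ over the lattice $\mathcal L=\gamma^{-1}(d\Z[i])$, whose index is $\N d\asymp L^2$. We always have $S(\mathcal L)\ll V^2$. Indeed, if $\mathcal L$ has two independent vectors of size $O(Y)$ then it has $O(V^2)$ points of that size, and otherwise at most two such points are primitive.

Call $\mathcal L$ \emph{good} if $\mathcal L=B\Z^2$ with $|B|\le KL$. Any other lattice contains some $x\ne0$ of size $O(L/K)$. Given $\gamma$ and $x$, there are $O(X^\eps)$ divisors $d$ of $\gamma x$. So the lattices which are not good contribute $O(X^\eps Z^2L^2V^2/K^2)$.

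For a good lattice, $S(\mathcal L)=\sum_vD(Bv)$, where $v$ runs over the primitive vectors of size $O(KV)$. By positivity,
\[
\sum_{\mathcal L\text{ good}}S(\mathcal L)^4\le\sum_{v_1,\dots,v_4}\ \sum_{|B|\le KL}\ \prod_{j=1}^4D(Bv_j).
\]
There are $O(K^4V^4)$ quadruples in which every vector is parallel to another one. They contribute $O(K^8L^4V^4)$.

In any other quadruple we may suppose that $v_1$ is parallel to none of the rest. We work modulo a prime $p\asymp K^3Y$, which is large enough to prevent wrapping around. Expand the condition $|B|\le KL$ in additive characters, at the cost of a factor $O(\log^4p)$. Replace $B$ by $B+\sum_{j=2}^4h_j(v_j^\perp)^T$ and average over $h_j\in(\Z/p)^2$. For $j\ge2$ the $j$th factor does not depend on $h_j$. The argument of the first factor is shifted by $\sum_j\det(v_1,v_j)h_j$, and these determinants are invertible modulo $p$. Three applications of Cauchy--Schwarz bound the sum over $B$ by $O(p^{4+\eps}\|D\|_{U^3(Y)})$. Since there are $O(K^8V^8)$ quadruples, we conclude that
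\begin{equation}\label{fourthmoment}
\sum_{\mathcal L\text{ good}}S(\mathcal L)^4\ll X^\eps K^CL^4V^4 .
\end{equation}

Let $r(\mathcal L)$ be the number of pairs $(d,\gamma)$ which give $\mathcal L$, so that $\sum r(\mathcal L)\ll L^2Z^2$. The lattice determines $\N d$, and hence determines $d$ up to $O(X^\eps)$ choices. If $(d,\gamma)$ and $(d,\gamma')$ give the same lattice, then $[d]^{-1}\gamma'\gamma^{-1}[d]$ is integral. By Cauchy--Schwarz and Lemma \ref{divisor},
\[
\sum r(\mathcal L)^2\ll X^\eps(L^2Z^2+Z^4).
\]
Finally, H\"older's inequality gives
\[
\sum_{\text{good}}r|S|\le\Big(\sum r\Big)^{1/2}\Big(\sum r^2\Big)^{1/4}\Big(\sum_{\text{good}}S^4\Big)^{1/4}\ll X^\eps K^CL^2Z^2V\Big(1+\frac LZ\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{I}
With $d$ running over non-zero Gaussian integers, we have
\[
\sum_{\N d\le X^{1+4\theta_2}}\Big|\sum_{d\mid v}U(v)\Big|+\sum_{\N d\le X^{2\theta_2}}\Big|\sum_{d\mid v}U(v)\log\N v\Big|\ll X^{2-c}.
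\]
\end{proposition}

\begin{proof}
We consider three ranges of $d$.

\begin{enumerate}
\item {\it Small $d$.} Let $\cK'$ be convex and $q_0\mid q$. Proposition \ref{equi} and \eqref{bump} give
\[
\sum_{v\in\cK',\ v\equiv a\,(q)}U(v)\ll q^CX^2\rho_*^c ,
\]
since the irregular points and the bumps meeting $\partial\cK'$ contribute $O(X^2\rho_*^c)$. Take $q=q_0\N d$, and use partial summation over discs for the logarithm. As $\theta_2$ is small in terms of $\theta_1$, this settles the range $\N d\le X^{2\theta_2}$ in both sums.

\item {\it Medium $d$.} The range $X^{2\theta_2}<\N d\le X^{1-2\theta_2}$ is covered by Proposition \ref{II}, with $\beta_n=1$.

\item {\it Large $d$.} Let $d\sim L$ with $X^{1/2-\theta_2}\le L\le X^{1/2+2\theta_2}$. Put $Y_1=\rho_*^{C_2}X^{1/2}$, where $C_2$ is a large absolute constant, and write
\[
U=U_{Y_1,\rho_*}+\kappa\cdot(w_{Y_1,\rho_*}-w_*).
\]
Since $\theta_1$ is small, Proposition \ref{mellin} with $j=3$ handles the second term.

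For the first term, put $V=\rho_*^{-c_2}$, $K=V^{c_2}$ and $Y=LV$, where $c_2$ is a small absolute constant. Apply Lemma \ref{group} with the parameters $Y$ and $K$. Up to $O(X^2/K)$ in $\ell^1$, the function $U_{Y_1,\rho_*}$ is a sum of $O(K^4)$ functions $\sum_{\gamma\in\cG'}D(\gamma^{-1}v)$, with $|\gamma|\le Z=KX/Y$. Here $D$ is the function $U_{Y_1,\rho_*}$ attached to a block of size $Y$. Corollary \ref{uniform} applies to that block and gives $\|D\|_{U^3(Y)}\ll V^{-8}$.

We have $L/Z\le L^2V/X\le VX^{4\theta_2}\le V^{3/2}$. Lemma \ref{fourth} and the divisor bound now give the estimate $O(X^{2+\eps}(1/K+K^CV^{-1/4}))$, which suffices when $c_2$ is small.\qedhere
\end{enumerate}
\end{proof}

\section{Results for hypotenuses}

\begin{proof}[Proof of Theorem \ref{main}]
For any small fixed $c'>0$, the points with $|v|\le X^{1-c'}$ contribute $O(X^{2-2c'+\eps})$ to both parts. We split the others according to their quadrant, their class modulo $q_0$, and dyadic squares. Conjugating $\Delta$ by a power of $[i]$, we reduce to proving both statements with a block $\cA$ of size $X$ in place of $\cO\cap\cK$.

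(a) For primitive $v$, the value $\Lambda(\N v)$ equals the von Mangoldt function of the ideal $(v)$. We use Vaughan's identity for ideals of $\Z[i]$. Let $\mu_0$ be the M\"obius function restricted to norms at most $X^{2\theta_2}$. Then
\[
\Lambda=\mu_0*\log\N+\Lambda*\beta,\qquad\beta=\mathbf 1_{(1)}-\mu_0*1,
\]
and $\beta$ is supported on norms greater than $X^{2\theta_2}$.

Sum this identity against $U$. The first term is covered by Proposition \ref{I}. In the second, write $v=mn$, where $m$ carries $\Lambda$. If $\N m\le X^{1+2\theta_2}$, then $n$ is not a unit, so $\beta(n)=-(\mu_0*1)(n)$ and Proposition \ref{I} applies again. Otherwise $X^{2\theta_2}<\N n\le4X^{1-2\theta_2}$, and Proposition \ref{II} applies with $n$ as the short variable. All coefficients are $O(X^\eps)$. Hence
\[
\sum_{v\in\cA}\Lambda(\N v)=\sum_v\kappa(v)w_*(v)\Lambda(\N v)+O(X^{2-c}).
\]

If $(\N b,q_0)>1$, the left side is $O(X^\eps)$. Suppose that $(\N b,q_0)=1$. A bump of $w_*$ varies only on scales at least $\rho_*Y_*/|\gamma|\ge X^{1-3\eta_0/4}$. We tile its support by squares of side $X^{1-\eta_0}$ and apply (F5). The imprimitive $v$ whose norm is a prime power are negligible. So each bump contributes, uniformly,
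\[
\frac{4q_0^2}{\pi\,\#(\Z[i]/q_0)^\times}\prod_{p\nmid q_0}(1-p^{-2})^{-1}+o(1)=\mathfrak S+o(1).
\]
There are $\#\cA+O(X^{2-c})$ bumps, and (a) follows.

(b) Let $(q,q_0)=1$, and let $v$ be primitive. If $q\mid\N v$, then $v$ lies in exactly one primitive ideal $(d)$ of norm $q$; otherwise it lies in none. There are $\prod_{p\mid q}(1+\chi_4(p))$ such ideals. By Proposition \ref{I}, it remains to evaluate $\sum_{d\mid v}\kappa(v)w_*(v)$.

Truncate $\kappa$ at $X^{1/100}$. By the divisor bound, the total error over all $d$ is $O(X^{2-c})$. Each remaining term is a sum over a translate of a square lattice of mesh $O(X^{0.6})$. This is much finer than the bumps, so we may replace sums by integrals, with relative error $O(X^{-1/4})$. Each bump then contributes
\[
\prod_{p\nmid q_0}(1-p^{-2})^{-1}\sum_{(f,q_0)=1}\frac{\mu(f)\,(f,q)}{qf^2}+O\Big(\frac{X^{-c}}q\Big)=\frac1q\prod_{p\mid q}\frac p{p+1}+O\Big(\frac{X^{-c}}q\Big).
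\]
Summing over the bumps, the ideals and $q$ proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $c_0<1$, and we put $\delta_0=1-c_0/2$.

(a) The critical exponent of $\Delta$ is the supremum of those of its finitely generated subgroups \cite{Sul}. Choose such a subgroup $\Delta'$ with exponent $\delta'>\delta_0$. Let $q_0$ be the integer attached to $\Delta'$, and choose $v_1\in\cO$ with $(\N v_1,q_0)=1$.

Let $n(X)$ count the points $v\in\Delta'v_1$ with $|v|\le X$ and $(\N v,q_0)=1$. The group $\Delta'\cap\Gamma(q_0)$ also has exponent $\delta'$, and it maps $v_1$ to points with $(\N v,q_0)=1$. Any $v$ equals $\gamma v_1$ for $O(X/|v|)$ matrices with $|\gamma|\le X$. So a bound $n(X)\ll X^s$ with $s>1$ would imply $2\delta'\le s$. It follows that $n(X)\ge X^{2\delta'-\eps}$ for arbitrarily large $X$.

Proper prime powers contribute $O(X^{1+\eps})$ to Theorem \ref{main}(a). For these $X$, there are therefore at least $X^{2\delta'-2\eps}$ points $v\in\cO$ with $|v|\le X$ and $\N v$ prime. An algebraic curve contains only $O(X)$ integer points of this size, so these points are Zariski dense.

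(b) There is a finitely generated $\Delta$ without parabolic elements and with $\delta>\delta_0$, for instance inside the commutator subgroup of $\Gamma(2)$; see \cite[\S1.1]{BK1}. The orbit of $(1,0)$ is unobstructed. After conjugating by a power of $[i]$, part (a) gives infinitely many positive $v=(a,b)\in\cO$ with $a^2+b^2$ prime.

Write $v=\gamma v_*$ with $\gamma\in\cM$ and $v_*=(1,1)$. The partial quotients of $a/b$ exceed by at most one the lengths of the runs of $\mathsf r$ and $\mathsf l$ in $\gamma$. By Lemma \ref{states}, every prefix of $\gamma$ lies in one of the cosets in $\Sigma$. A run of length $\#\Sigma$ would give two prefixes in the same coset, and hence a parabolic element of $\Delta$. We may therefore take $A=\#\Sigma$.
\end{proof}

\end{document}
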